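\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bT}{\mathbf T}
\newcommand{\bU}{\mathbf U}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
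\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title[Grothendieck--Serre with non-degenerate ramification]
{On the Grothendieck--Serre conjecture for regular local rings with non-degenerate ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a regular local ring of mixed characteristic $(0,p)$. We prove the Grothendieck--Serre conjecture for all reductive $R$-group schemes when $p$ is Newton non-degenerate in $R$, and also when $p$ has order prime to $p$ and its initial form defines a smooth projective hypersurface. This covers the general ramified ring of any dimension and any ramification order prime to $p$. We also prove the conjecture for semi-local rings of smooth schemes over any excellent regular ring of dimension at most three.
\end{abstract}

\maketitle

\section{Main results}

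Let $R$ be a regular semi-local domain and $\bG$ a reductive $R$-group scheme in the sense of \cite[Exp.~XIX]{SGA3}. The conjecture of Grothendieck and Serre says that the map
\[
H^1_{\text{\'et}}(R,\bG)\to H^1_{\text{\'et}}(\Frac R,\bG)
\]
has trivial kernel. We say that \emph{the conjecture holds for $R$} if this is so for every $\bG$.

The conjecture holds if $R$ contains a field \cite{FP,Pan} or has dimension one \cite{Gu1}. Guo and Panin \cite{GP} proved that a generically trivial principal bundle on a smooth projective scheme over a mixed characteristic DVR is semi-locally trivial if the group is defined over the DVR. Other unramified cases were treated in \cite{C,CF,GL}. Liu has now settled the whole unramified case.

\begin{thm}[{\cite{Liu}}]\label{th:liu}
The conjecture holds for every Noetherian semi-local domain that is flat and geometrically regular over a Dedekind ring.
\end{thm}

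For ramified rings, that is, when $p$ lies in the square of the maximal ideal, there are results for particular groups: tori \cite{CS}, quasi-split groups in dimension two \cite{Gu2}, and special orthogonal groups when $2$ is invertible \cite{Tu}. Here we treat all reductive groups over two classes of ramified rings of unbounded dimension.

Throughout, $\Lambda$ is a DVR of mixed characteristic $(0,p)$ and $\pi$ is a uniformizer.

\begin{defn}\label{def:nd}
Let $R$ be a regular local ring dominating $\Lambda$, with residue field $k$. Suppose that
\begin{equation}\label{eq:pi}
\pi=\sum_{\alpha\in S}u_\alpha x^\alpha,\qquad u_\alpha\in R,
\end{equation}
where $x_1,\dots,x_n$ is part of a regular system of parameters and $S\subset\mathbb N^n-\{0\}$ is finite. Put $f=\sum\bar u_\alpha X^\alpha\in k[X_1,\dots,X_n]$. We call $\pi$ \emph{non-degenerate in $R$} if some such expression satisfies one of the following conditions.
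\begin{itemize}
\item[(N1)] $S$ consists of the exponents of one degree $e$, and $df$ has no zero on $\bar k^n-\{0\}$.
\item[(N2)] For each compact face $\tau$ of the convex hull of $S+\mathbb R_{\ge0}^n$, the differential of $f_\tau=\sum_{\alpha\in S\cap\tau}\bar u_\alpha X^\alpha$ has no zero on $(\bar k^\times)^n$.
\end{itemize}
\end{defn}

Condition (N2) is Kouchnirenko's Newton non-degeneracy \cite{Ko}. Our main result is the following.

\begin{thm}\label{th:main}
Let $R$ be a regular local ring of mixed characteristic $(0,p)$. The conjecture holds for $R$ in each of the following cases.
\begin{itemize}
\item[(a)] The uniformizer $p$ of $\Z_{(p)}$ is non-degenerate in $R$.
\item[(b)] $R$ is essentially of finite type over $\Lambda$, the element $\pi$ is non-degenerate in $R$, and $R/(x_1,\dots,x_n)$ is essentially smooth over $\Lambda/\pi$. The last condition is automatic if $\Lambda/\pi$ is perfect.
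\end{itemize}
\end{thm}

For example, let $\mathfrak m$ be the maximal ideal, let $p\in\mathfrak m^e-\mathfrak m^{e+1}$ with $p\nmid e$, and suppose that the class of $p$ in $\mathfrak m^e/\mathfrak m^{e+1}$ defines a smooth projective hypersurface. Then (N1) holds by Euler's formula. For each dimension and each such $e$, this is a dense open condition on the initial form. The unramified rings are the case $e=1$. Condition (N2) holds, for instance, if $p$ is a unit times $x_1^{a_1}\cdots x_n^{a_n}$ with some $a_i$ prime to $p$, or if $p=x_1^{a_1}+\dots+x_n^{a_n}$ with all $a_i$ prime to $p$.

The second result replaces the DVR of \cite{GP} by a base of dimension up to three, with no condition on its ramification.

\begin{thm}\label{th:three}
Let $A$ be an excellent regular ring of dimension at most $3$. The conjecture holds for every Noetherian semi-local domain that is flat and geometrically regular over $A$. In particular, on a smooth quasi-projective $A$-scheme $X$, every generically trivial principal bundle under a reductive $X$-group scheme is Zariski semi-locally trivial.
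\end{thm}

We deduce both theorems from Theorem \ref{th:liu} and Theorems \ref{th:descent} and \ref{th:princ} below. Their statements need some terminology.

We use derived schemes, based on simplicial rings \cite{TV}, to keep track of excess intersections. Call a derived scheme \emph{projective} if its truncation is projective over a Noetherian ring, it has a line bundle that is ample on the truncation, and its structure sheaf has finitely many non-zero homotopy sheaves, all coherent. Serre's vanishing and generation theorems hold for these, by induction on the Postnikov tower.

Let $\cX$ be a regular scheme. A \emph{standard blow-up} $\cY\to\cX$ is a blow-up with regular center of pure codimension $2$ such that, for some vector bundle $\cV$ of rank $m+1$, the scheme $\cY$ is cut out in $\P(\cV)$ by sections of $m$ line bundles of relative degree one. Blowing up a transversal intersection of two regular divisors is an example, with $m=1$.

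An \emph{elementary morphism} is any derived base change of a standard blow-up for which $\cX$ and the center are smooth and quasi-projective over $\Z$. A \emph{tower} is a finite composite of elementary morphisms. A morphism $M\to X$ is \emph{dominated} if some tower over $X$ has an $X$-morphism to $M$. Dominated morphisms are stable under composition and flat base change. A tower over a Noetherian affine scheme is projective.

A regular scheme $\cX$ is \emph{good} if, on every smooth $\cX$-scheme, the generically trivial principal bundles under reductive group schemes are Zariski locally trivial. By Theorem \ref{th:liu}, smooth $\Z$-schemes are good.

Finally, consider data of the following kind:
\begin{equation}\label{eq:data}
\begin{gathered}
\text{a smooth affine $\Z$-scheme $T$, a closed reductive subgroup $\bG\subset\GL_{r,T}$,}\\
\text{and a principal $\bG$-bundle $\cG\subset\GL_{r,T}$, with $\bG$ acting on the right.}
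\end{gathered}
\end{equation}
For a regular $T$-scheme $\cX$, call a morphism $X\to\cX$ \emph{liftable} if it factors through a smooth quasi-projective $\cX$-scheme $Z$ such that $\cG$ is trivial at the generic points of $Z$.

\begin{thm}[Descent along a blow-up]\label{th:descent}
Let $\cX$ be a regular $T$-scheme, quasi-projective over a Noetherian ring. Let $\cY\to\cX$ be a standard blow-up with $\cY$ good. Let $X$ be a projective derived scheme with a morphism to $\cX$, and put $Y=X\times^{\mathbf L}_{\cX}\cY$. If $Y\to\cY$ is liftable, then $X\to\cX$ is liftable.
\end{thm}

For a finite non-empty set $S\subset\mathbb N^n$ put
\[
\cB_S=\Spec\Lambda[x_1,\dots,x_n,(z_\alpha)_{\alpha\in S}]\Big/\Big(\sum_{\alpha\in S}z_\alpha x^\alpha-\pi\Big).
\]
This scheme is integral and regular. Indeed, it is smooth over $\Lambda$ where some $x^\alpha$ is invertible. At any other point, the equation reduces to the regular parameter $-\pi$ modulo the $x_i$ vanishing there.

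\begin{thm}[Weak principalization]\label{th:princ}
Let $X_0$ be either $\cB_S$ or $\A^d_A$, where $A$ is an excellent regular domain of dimension at most $3$. Then the blow-up of $X_0$ in any non-zero ideal is dominated.
\end{thm}

\begin{rem}
We do not prove the conjecture for all regular local rings. The proof of Proposition \ref{pr:smooth} would give it if Theorem \ref{th:princ} held for all regular affine schemes, but our proof of that theorem uses the rationality of $X_0$.
\end{rem}

Several ideas are borrowed. The proof of Theorem \ref{th:descent} makes rational curves unobstructed, as is done by other means in \cite{KMM}. It relies on a finite determinacy argument of the kind found in \cite{El}. The proof of Theorem \ref{th:princ} combines MacLane's expansions in key polynomials \cite{Mac} with the toric flattening of \cite{AK}. The stack in the last section comes from Olsson's description of logarithmic smoothness \cite{Ol}. Non-flat complete intersection morphisms and Popescu's approximation theorem \cite{Po} are applied to ramified rings in \cite{Tu}.

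Section \ref{sec:lemmas} contains two lemmas on principal bundles. Sections \ref{sec:descent} and \ref{sec:princ} prove Theorems \ref{th:descent} and \ref{th:princ}. Section \ref{sec:main} proves Theorem \ref{th:three} and then Theorem \ref{th:main}.

\section{Two lemmas on principal bundles}\label{sec:lemmas}

The first lemma is a form of the classical construction of toroidal embeddings of reductive groups.

\begin{lem}\label{lem:univ}
Any reductive group scheme and principal bundle over a regular semi-local domain $R$ are pulled back from data \eqref{eq:data} along a morphism $\Spec R\to T$. One can arrange that
\begin{itemize}
\item[(i)] $(\bG,\cG)$ is the twist of a split group with its trivial bundle by a principal $\bH$-bundle on $T$, for a smooth affine $\Z$-group $\bH$;
\item[(ii)] there is a birational $T$-morphism $\cG\to\overline\cG$ with $\overline\cG$ smooth and projective over $T$.
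\end{itemize}
\end{lem}

\begin{proof}
Let $\bG_0$ be the pinned split form over $\Z$, with maximal torus $\bT_0$, Weyl group $W$ and simple roots $\alpha_i$. Since $R$ is normal and Noetherian, the given pair is a twist by a principal bundle under
\[
\bH=\bG_0\rtimes(\bG_0^{\rm ad}\rtimes\Psi),
\]
where $\Psi$ is a finite group of pinned automorphisms \cite[Exp.~X, \S5; Exp.~XXIV, 1.3]{SGA3}. Embed $\bH$ in $\GL_N$. The quotient $T=\GL_N/\bH$ is smooth, and it is affine because $\bH^0$ is reductive \cite[9.4.1, 9.7.5]{Al}. As $R$ is semi-local, our $\bH$-bundle is pulled back from $T$. The twisted group $\bG$ acts faithfully on a vector bundle over the affine scheme $T$, so it embeds in some $\GL_{r,T}$. Replace $T$ by the total space of $\cG\times^{\bG}\GL_r$, to which $\Spec R$ lifts. This gives \eqref{eq:data} and (i).

For (ii) we use the wonderful compactification $\mathbf X$ of $\bG_0^{\rm ad}$ over $\Z$ \cite{DS,Li}. It is smooth and projective, has ample anticanonical bundle, and carries actions of $\bG_0\times\bG_0$ and $\Psi$. The translates of its open cell $\bU^-\times\Spec\Z[\alpha_i^{-1}]\times\bU$ cover every geometric fibre.

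Choose a lattice polytope $\Pi\subset X^*(\bT_0)_{\mathbb R}$, invariant under $W\rtimes\Psi$, whose normal fan is smooth and refines the fan of Weyl chambers \cite{CHS}. Let $V_\lambda$ run over the Weyl modules of the dominant weights in $\Pi$. Their weights are exactly the lattice points of $\Pi$. Let $\overline\bG_0$ be the schematic image of $\bG_0$ in $\mathbf X\times\P(\bigoplus\End V_\lambda)$.

Over the open cell, $\overline\bG_0$ equals $\bU^-\times\overline\bT_0\times\bU$, where $\overline\bT_0$ is the closure of $\bT_0$ over $\Spec\Z[\alpha_i^{-1}]$. This closure has one affine chart for each dominant vertex $\lambda$ of $\Pi$, with monoid generated by the $-\alpha_i$ and the lattice points of $\Pi-\lambda$. The condition on the fan makes $\lambda$ strictly dominant, so $\lambda-\alpha_i\in\Pi$. The monoid is therefore generated by a basis of $X^*(\bT_0)$. By translation, $\overline\bG_0$ is smooth, and it is birational to $\bG_0$. It has an $\bH$-action and an $\bH$-linearized ample bundle. Its twist is the required $\overline\cG$.
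\end{proof}

In the next lemma $\Theta$ denotes the tangent bundle relative to $\cY$.

\begin{lem}\label{lem:tube}
Let $\cY$ be a regular $T$-scheme, and let $Z\subset\Omega$ be a closed immersion of smooth $\cY$-schemes, with normal bundle $\mathcal N$. Let $\Delta\subset Z$ be an effective Cartier divisor. Let $s\in\cG(Z-\Delta)$ be such that the entries of the matrices $s$ and $s^{-1}$ have poles bounded by $c\Delta$. Fix $N\ge2c+2$, and identify $Z$ with its strict transform in the blow-up of $\Omega$ along $N\Delta$. Then $Z$ has an open neighbourhood $U$ in this blow-up, smooth over $\cY$, such that
\begin{itemize}
\item[(i)] there is an exact sequence $0\to\Theta_Z\to\Theta_U|_Z\to\mathcal N(-N\Delta)\to0$;
\item[(ii)] there is a map $\Theta_\Omega|_Z(-N\Delta)\to\Theta_U|_Z$ which is an isomorphism off $\Delta$;
\item[(iii)] $\cG_Z$ extends to a generically trivial principal $\bG$-bundle $\cE$ on $U$.
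\end{itemize}
\end{lem}

\begin{proof}
Locally let $\Omega=\Spec C$, let $F_1,\dots,F_l$ be equations of $Z$ with independent differentials, and let $\delta\in C$ lift an equation of $\Delta$. The blow-up has the chart
\[
\Spec C[w_1,\dots,w_l]/(F_i-\delta^Nw_i).
\]
Here $Z$ is given by $w=0$, and the chart is smooth along $Z$. Let $U$ be the union of the smooth loci of these charts. The equations show that $\Theta_U|_Z$ is the preimage of $\mathcal N(-N\Delta)$ in $\Theta_\Omega|_Z$. This gives (i) and (ii).

Let $D\subset U$ be the exceptional divisor, with local equation $\delta^N$, and let $\rho:D\to N\Delta\subset Z$ be the projection. Take a small affine open $\Spec B\subset U$, and let $\hat B$ be the $\delta$-adic completion. By smoothness, $\rho$ extends to a $\cY$-morphism $\hat\rho:\Spec\hat B\to Z$. Since $\hat\rho^*\delta\equiv\delta\bmod\delta^N$, the element $\hat\rho^*\delta$ is a unit times $\delta$. We obtain $\hat s=s\circ\hat\rho\in\cG(\hat B[1/\delta])$. Use $\hat s$ to glue the trivial bundle over $B[1/\delta]$ to $\cG$ over $\hat B$ \cite[Lemma~2.2.11]{BC}. The result is a bundle over $B$ with a trivialization off $D$.

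Another extension of $\rho$ agrees with $\hat\rho$ modulo $\delta^N$. It therefore gives a section $\hat s'$ such that $\hat s'-\hat s$ has entries in $\delta^{N-1-c}\hat B$. Then $\hat s'\hat s^{-1}-1$ has entries in $\delta^{N-1-2c}\hat B\subset\delta\hat B$. The automorphism group scheme of $\cG$ is closed in $\GL_{r,T}$, acting by left multiplication. So $\hat s'\hat s^{-1}$ is an automorphism of $\cG$ over $\hat B$.

Thus the glued bundle with its trivialization does not depend on $\hat\rho$, up to an isomorphism. This isomorphism is unique because $\delta$ is not a zero divisor. The local bundles therefore glue to a bundle $\cE$ on $U$, trivialized off $D$. Finally, $\hat\rho|_Z$ agrees with the identity modulo $\delta^N$. The same estimate and uniqueness, applied on $Z$, identify $\cE|_Z$ and its trivialization with $(\cG_Z,s)$.
\end{proof}

\section{Proof of Theorem \ref{th:descent}}\label{sec:descent}

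Let $\gamma:Y\to Z$ be a lift as in the definition of liftability. The letter $q$ will denote any projection to $X$. For a point $x\in X$, let $F_x$ be the classical fibre of $Y$ over $x$. It is a point or a projective line. Call $x$ \emph{obstructed} if $H^1(F_x,\gamma^*\Theta_{Z/\cY})\ne0$. The obstructed points form a closed subset of $X$.

\medskip\noindent
\textbf{Step 1: the lift can be chosen with no obstructed points.}
By Noetherian induction, it suffices to remove one obstructed point $x_0$ without creating others.

Since $\cY$ is good, $\cG$ is Zariski locally trivial on $Z$. So it has a section $s$ on a dense affine open subset containing the image of the generic point of $F_{x_0}$. As $Z$ is regular, the complement is the support of an effective Cartier divisor $\Delta$. Choose $c$ and $N$ for $s$ as in Lemma \ref{lem:tube}.

Fix an immersion $Z\subset\P^a_\cY$. The degrees of $\gamma^*\cO(\Delta)$ on the lines $F_x$ are bounded. So a high power of an ample bundle gives a morphism $Y\to\P^b$ whose degree on each of these lines is at least that of $\gamma^*\cO(N\Delta)$. Put $Z'=Z\times\P^b$, and let $\gamma':Y\to Z'$ be the product morphism. By the Segre embedding, $Z'$ is closed in an open subset $\Omega$ of a projective space over $\cY$. We write $\Delta$ and $s$ also for their pull-backs to $Z'$. The same $c$ and $N$ work for them.

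The Euler sequence shows that $\gamma'^*\big(\Theta_\Omega(-N\Delta)\big)$ is globally generated on every $F_x$. So is its quotient $\gamma'^*\big(\mathcal N(-N\Delta)\big)$. Apply Lemma \ref{lem:tube} to $Z'\subset\Omega$, obtaining $U$ and $\cE$. By part (i), $H^1(F_x,\gamma'^*\Theta_U)=0$ whenever $x$ was not obstructed. By part (ii), $\gamma'^*\Theta_U$ has on $F_{x_0}$ a globally generated subsheaf of full rank. So its $H^1$ vanishes there too.

Put $Z^+=\Isom_U(\cE,\cG_U)$. This scheme is smooth and affine over $U$, and $\cG$ is generically trivial on it. By part (iii), $\gamma'$ lifts to $Z^+$. The bundle $\Theta_{Z^+/U}$ is the adjoint bundle of $\cG$. It comes from $T$, so it is trivial on every $F_x$. Hence $Z^+$ has the required property.

\medskip\noindent
\textbf{Step 2: extension to the projective bundle.}
Dropping the equations of $\cY$ one at a time gives a chain
\[
\cY=\cW_0\subset\cW_1\subset\dots\subset\cW_m=\P(\cV).
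\]
The fibres of $\cW_j\to\cX$ have dimension $j$ off the center and at most $j+1$ over it. So $\cW_j$ has the expected codimension, and it is an effective Cartier divisor in $\cW_{j+1}$. Put $W_j=X\times^{\mathbf L}_\cX\cW_j$. The Koszul complex gives $Rq_*\cO_{W_j}=\cO_X$.

Call a complex on $W_j$ \emph{acyclic} if its image under $Rq_*$ has no cohomology in positive degrees. This property passes to extensions and cones. We construct inductively
\begin{itemize}
\item smooth quasi-projective morphisms $Z_j\to\cW_j$;
\item lifts $\gamma_j:W_j\to Z_j$ with $\gamma_j^*\Theta_{Z_j/\cW_j}$ acyclic;
\item $\cW_j$-morphisms $Z_{j+1}|_{\cW_j}\to Z_j$.
\end{itemize}
Take $(Z_0,\gamma_0)$ from Step 1. Acyclicity holds because the fibres have dimension at most one and no point is obstructed.

Suppose that $(Z_j,\gamma_j)$ is given. Embed $Z_j$ in $\P^a_{\cW_j}$, and let $L$ be a high power of an ample bundle on $W_{j+1}$. Then $L'=L|_{W_j}\otimes\gamma_j^*\cO(-1)$ is acyclic and defines a morphism $W_j\to\P^b$. Put $Z_j'=Z_j\times\P^b$. The composite of $W_j\to Z_j'$ with the Segre embedding is given by sections of $L|_{W_j}$. These extend to $W_{j+1}$ by Serre vanishing. Add to them sections generating $L(-W_j)$, and enlarge the projective space linearly. We obtain an open subset $\Omega$ of a projective space over $\cW_{j+1}$, a closed immersion $Z_j'\subset\Omega|_{\cW_j}$, and a morphism $W_{j+1}\to\Omega$ extending $W_j\to Z_j'$.

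Consider the functor on derived $\cW_{j+1}$-schemes $W$ which classifies a $\cW_{j+1}$-morphism $W\to\Omega$ together with a factorization of its derived restriction to $\cW_j$ through $Z_j'$. Let $\sigma$ be a local equation of $\cW_j$, and let $F_i$ lift local equations of $Z_j'$ with independent differentials. Locally the functor is the derived zero locus of the $F_i-\sigma w_i$, with new variables $w_i$. This locus is smooth over $\cW_{j+1}$. So the functor is represented by an ordinary smooth $\cW_{j+1}$-scheme $Z_{j+1}$, affine over $\Omega$. It is the dilatation of $\Omega$ along $Z_j'$.

By construction we have a lift $\gamma_{j+1}$ and a morphism $Z_{j+1}|_{\cW_j}\to Z_j'\to Z_j$. Write $i:W_j\to W_{j+1}$. The description of the functor gives an exact triangle on $W_{j+1}$, with pull-backs omitted:
\[
\Theta_{\Omega/\cW_{j+1}}(-W_j)\to\Theta_{Z_{j+1}/\cW_{j+1}}\to i_*\Theta_{Z_j'/\cW_j}.
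\]
The first term is the cone of a map from $\cO(-W_j)$ to a sum of copies of $L(-W_j)$. It is acyclic, because $Rq_*\cO(-W_j)=0$ and $L$ is sufficiently ample. The bundle in the last term is the sum of $\Theta_{Z_j/\cW_j}$ and the cone of a map $\cO_{W_j}\to L'^{\,\oplus(b+1)}$. It is acyclic too. So the middle term is acyclic, and the induction is complete.

\medskip\noindent
\textbf{Step 3: the scheme of sections.}
Since $\P(\cV)\to\cX$ is flat and projective, the sections of $Z_m\to\P(\cV)$ are represented by an open subscheme of a Hilbert scheme over $\cX$. Let $\cX'$ be its open part where the pull-back of $\Theta_{Z_m/\P(\cV)}$ has no higher cohomology. Then $\cX'$ is smooth over $\cX$, and its relative tangent bundle is the derived direct image of that pull-back.

Thus $\cX'$ and the corresponding open part of the derived functor of sections agree on ordinary rings and have the same cotangent complex. By induction on the Postnikov tower, they agree on $X$. So $\gamma_m$ gives a lift $X\to\cX'$. Keeping the finitely many Hilbert polynomials that occur, we may assume that $\cX'$ is quasi-projective.

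Restrict the universal section to $\cY$ and compose it with the morphisms of Step 2. This gives a $\cY$-morphism $\cY\times_\cX\cX'\to Z_0$. Since $\cG$ is Zariski locally trivial on $Z_0$, it is generically trivial on $\cY\times_\cX\cX'$. This scheme is birational to $\cX'$. Hence $X\to\cX$ is liftable. \qed

\section{Proof of Theorem \ref{th:princ}}\label{sec:princ}

We use the following combinatorial fact \cite{Go}.
\begin{itemize}
\item[(G)] Let $D$ be a simple normal crossings divisor on a regular scheme. Finitely many rational functions with divisors supported on $D$ become morphisms to $\P^1$ after a sequence of blow-ups, each along the intersection of two components of the total transform of $D$.
\end{itemize}

\begin{lem}\label{lem:centers}
Let $M$ be regular and projective over a Noetherian ring. The blow-up of $M$ along a regular center of codimension $2$, or along a closed point, is dominated.
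\end{lem}

\begin{proof}
Let $I$ be the ideal of a center of codimension $2$. For $L$ sufficiently ample, $H^2(M,L)=0$ and $\mathcal Ext^1(I,L)$ is globally generated. So this sheaf is generated by global extension classes. As in Serre's construction, they give an exact sequence
\[
0\to L^{\oplus m}\to\cV\to I\to0
\]
with $\cV$ locally free. The bundles $L$ and $\cV$ are pulled back from a product of Grassmannians over $\Z$. So the map $L^{\oplus m}\to\cV$ is pulled back from the total space of a Hom bundle on that product. Let $\cX$ be the open subset of this total space where the corank is at most one. The corank one locus in $\cX$ is smooth of codimension $2$. Its blow-up is the projectivization of the cokernel, and so it is standard. The derived base change to $M$ is $\P(I)$, because $\P(I)$ has the expected codimension in $\P(\cV)$. This is the blow-up of $I$.

For a closed point, choose sections of a very ample bundle which form a regular system of parameters there. They map $M$ to the total space of some $\cO(1)^{\oplus l}$ over $\P^a_\Z$. By (G), the blow-up of the zero section is dominated by a tower. Its base change to $M$ maps to the point blow-up near the point. Away from the point there is a unique $M$-morphism to that blow-up, and the two morphisms glue.
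\end{proof}

Now let $A$ be any excellent domain with fraction field $K$. Let $X_0$ be an integral affine $A$-scheme of finite type with function field $K(t_1,\dots,t_d)$.

A \emph{key of level $i$} is a monic irreducible polynomial in $t_i$ over $K(t_1,\dots,t_{i-1})$. Every non-zero rational function is uniquely a product of an element of $K^\times$ and powers of keys. For a set $\Phi$ of keys, let $\Gamma(\Phi)$ be the group generated by $K^\times$ and $\Phi$. If $\varphi,\psi$ have the same level and $\deg\psi\le\deg\varphi$, there is a unique expansion
\begin{equation}\label{eq:exp}
\varphi=\sum_ja_j\psi^j,\qquad\deg a_j<\deg\psi.
\end{equation}
Call $\Phi$ \emph{closed} if, for all such $\varphi,\psi\in\Phi$, the non-zero $a_j$ lie in $\Gamma(\Phi)$. The keys occurring in $a_j$ have lower level than $\psi$, or the same level and lower degree. So, by descending induction on level and degree, every finite set of keys lies in a finite closed set.

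Let $\Gamma=\Gamma(\Phi)$. A \emph{$\Gamma$-model} is an integral scheme, projective and birational over $X_0$, which is covered by spectra of $A$-algebras generated by elements of $\Gamma$. Call $\Gamma$ \emph{admissible} if any finitely many of its elements become morphisms to $\P^1$ on some Cohen--Macaulay $\Gamma$-model $M$ with $M\to X_0$ dominated.

In the next two lemmas, $\Phi$ is a closed set containing $t_1,\dots,t_d$, and $\varphi\notin\Phi$ is a key such that $\Phi\cup\{\varphi\}$ is closed. We write $\Phi_\varphi$ for the set of keys in $\Phi$ of the same level as $\varphi$, and we assume that they have degree at most $\deg\varphi$. All these sets are finite.

\begin{lem}\label{lem:nocancel}
Let $\xi$ be a point of codimension one on a $\Gamma(\Phi)$-model. Let $w$ be the valuation at a point over $\xi$ of the normalization. If $w$ is non-trivial on $\Gamma(\Phi)$, then for some $\psi\in\Phi_\varphi$ the expansion \eqref{eq:exp} satisfies $w(\varphi)=\min_jw(a_j\psi^j)$.
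\end{lem}

\begin{proof}
We write $\ini(g)$ for the initial form of $g$ in the fraction field $\kappa(w)(\tau)$ of the graded ring of $w$. Let $L_i$ be the subfield generated by the initial forms of $K^\times$ and of the keys in $\Phi$ of level at most $i$.

Let $\mathfrak p\subset A$ be the image of $\xi$. By the dimension formula, $\kappa(\xi)$ has transcendence degree $\hgt\mathfrak p+d-1$ over $\kappa(\mathfrak p)$. The field $L_d$ contains $\kappa(\xi)$, by the definition of a model. It also contains a homogeneous element of non-zero degree. So its transcendence degree over $\kappa(\mathfrak p)$ is at least $\hgt\mathfrak p+d$. That of $L_0$ is at most $\hgt\mathfrak p$, by Abhyankar's inequality. Hence $L_d/L_0$ has transcendence degree at least $d$.

Suppose that $L_i/L_{i-1}$ is not algebraic. Choose $\psi\in\Phi$ of level $i$ and of least degree such that $\ini(\psi)$ is transcendental over $L_{i-1}$. Expand in powers of $\psi$ any key in $\Phi\cup\{\varphi\}$ of level $i$ and of degree at least $\deg\psi$. By closedness and the choice of $\psi$, the initial forms of the coefficients are algebraic over $L_{i-1}$. So the terms of least value cannot cancel. In particular, the initial form of that key is algebraic over $L_{i-1}(\ini\psi)$.

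Each $L_i/L_{i-1}$ therefore has transcendence degree at most one, and hence exactly one. Apply the preceding paragraph to the level of $\varphi$.
\end{proof}

\begin{lem}\label{lem:step}
If $\Gamma(\Phi)$ is admissible, then so is $\Gamma(\Phi\cup\{\varphi\})$.
\end{lem}

\begin{proof}
Take finitely many elements $\varphi^{b_i}m_i$ with $b_i\in\Z$ and $m_i\in\Gamma(\Phi)$, for $1\le i\le l$. Enlarge the list so that the $m_i$ include the non-zero terms $a_j\psi^j$ of \eqref{eq:exp} for every $\psi\in\Phi_\varphi$. Let $J_\psi$ be the set of indices of these terms.

Choose a smooth projective fan in $\mathbb R^l$ on each of whose cones the linear forms $0$, $v_i$ and $-v_i/b_i$ (for $b_i\ne0$) are totally ordered. Let $\Sigma$ be its toric scheme over $\Z$, with characters $\chi_1,\dots,\chi_l$. The function
\[
\mu(v)=\max_{\psi\in\Phi_\varphi}\ \min_{i\in J_\psi}v_i
\]
equals one of the $v_i$ on each cone. Write $\chi$ for the corresponding $\chi_i$ on each chart. Let $V\to\Sigma$ be the line bundle with fibre coordinate $y/\chi$, where $y$ is a new character. It is a smooth toric scheme whose fan has support $\{v_y\ge\mu(v)\}$.

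Subdivide this fan by the hyperplanes $b_iv_y+v_i=0$. This gives a projective birational toric morphism $V'\to V$ on which each $y^{b_i}\chi_i$ is a morphism to $\P^1$. By (G), it is dominated. By the choice of $\Sigma$, every cone of $V'$ maps onto a cone of $\Sigma$. So $V'\to\Sigma$ has fibres of pure dimension one \cite[Lemma~4.1]{AK}. Normal toric schemes are Cohen--Macaulay, so this morphism is flat with Cohen--Macaulay fibres. Also, $V'\to V$ is quasi-finite off the zero section. Indeed, it is equivariant for the scaling of $y$, which is transitive on the non-zero points of each geometric fibre of $V$.

By admissibility there is a dominated Cohen--Macaulay $\Gamma(\Phi)$-model $M$ on which $\chi_i\mapsto m_i$ defines a morphism $M\to\Sigma$. To find it, apply the definition to the ratios of the coordinates of a monomial projective embedding of $\Sigma$. Locally on $M$, the pull-back $m$ of $\chi$ divides all terms of one of the expansions \eqref{eq:exp}. So $\varphi/m$ is regular, and $y\mapsto\varphi$ defines a morphism $M\to V$.

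The scheme $M\times_\Sigma V'$ is Cohen--Macaulay and flat over $M$, with generic fibre an affine line. So it is integral. The derived fibre product
\[
M'=M\times^{\mathbf L}_VV'
\]
is cut out in it by the single local equation $y/\chi=\varphi/m$. Hence $M'$ is an ordinary Cohen--Macaulay scheme, and $M'\to M$ is dominated.

We claim that every component of $M'$ dominates $M$. Otherwise, by flatness, $M'$ would have a one-dimensional fibre over a point $\xi\in M$ of codimension one. The morphism $V'\to V$ is an isomorphism over the open torus of $\Sigma$, so $\xi$ maps to the boundary of $\Sigma$. Thus Lemma \ref{lem:nocancel} applies, and it gives $w(\varphi)\le w(m)$. So $\varphi/m$ is a unit at $\xi$, and $\xi$ maps off the zero section of $V$. The fibre over $\xi$ is then finite, a contradiction.

It follows that $M'$ is integral and birational to $M$. Its affine charts are generated over those of $M$ by monomials in $\varphi$ and the $m_i$. So $M'$ is the required model.
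\end{proof}

\begin{proof}[Proof of Theorem \ref{th:princ}]
It suffices to find a finite closed set $\Phi_0$ of keys of degree one, containing all the variables, such that $\Gamma(\Phi_0)$ is admissible. Indeed, given a non-zero ideal, choose a finite closed set $\Phi\supset\Phi_0$ such that $\Gamma(\Phi)$ contains generators of the ideal. Add the keys of $\Phi-\Phi_0$ one at a time, in order of increasing level and then of increasing degree. Each intermediate set is closed, and Lemma \ref{lem:step} applies at each step. So the ratios of the generators become morphisms to $\P^1$ on a dominated model. The ideal is invertible on that model, which therefore maps to the blow-up.

\medskip\noindent
\emph{The case $X_0=\A^d_A$.} Take $\Phi_0=\{t_1,\dots,t_d\}$. By \cite[Chapter~1]{CJS}, the preimage of a closed subset of dimension at most $2$ in an excellent regular scheme can be made a simple normal crossings divisor by blow-ups in regular centers. Apply this to the zeros and poles in $\Spec A$ of finitely many given elements of $K^\times$. Multiply by $\A^d$, add the coordinate hyperplanes, and apply (G). The result is a regular $\Gamma(\Phi_0)$-model, which is dominated by Lemma \ref{lem:centers}.

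\medskip\noindent
\emph{The case $X_0=\cB_S$.} Here $A=\Lambda$. Write $S=\{\alpha_1,\dots,\alpha_l\}$ and $z_j=z_{\alpha_j}$, and put
\[
s_j=\sum_{i>j}z_ix^{\alpha_i}\qquad(0\le j<l).
\]
On $\cB_S$ we have $s_0=\pi$. Its function field is purely transcendental over $K$ in the ordered variables $x_1,\dots,x_n,s_1,\dots,s_{l-1}$. Let $\Phi_0$ consist of these variables and the $s_j-s_{j-1}$ for $1\le j<l$. This set is closed, and $\Gamma(\Phi_0)$ is generated by $\Lambda^\times$ and all the $x_i,z_j,s_j$.

We first work on $P=\Spec\Z[x,z]$. We claim that, after standard blow-ups with $\Z$-smooth centers, the divisors of all the $x_i,z_j,s_j$ are supported on a simple normal crossings divisor relative to $\Z$. The function $s_{l-1}$ is a monomial. Suppose that the claim holds for $s_j,\dots,s_{l-1}$ and the variables $x,z_{j+1},\dots,z_l$. Multiply by the affine line with coordinate $z_j$, and add the divisor $z_j=0$. By (G), make $u=z_jx^{\alpha_j}/s_j$ a morphism to $\P^1$. The scaling of $z_j$ preserves all strata and scales $u$ with weight one. So the divisor $u=-1$ is smooth and transversal to all strata. Since $s_{j-1}=s_j(1+u)$, adding this divisor completes the induction.

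Given finitely many monomials in the $x_i,z_j,s_j$, apply (G) once more to make them morphisms to $\P^1$. Call the result $P'\to P$. At every stage, each boundary component is locally defined by such a monomial. So the charts of $P'$ are generated by such monomials.

The derived base change of $P'$ to $\cB_S$ is the Cartier divisor $M=\{s_0=\pi\}$ in $P'_\Lambda$. In particular, it is Cohen--Macaulay. Each exceptional divisor of $P'_\Lambda$ is flat over $\Lambda$ and stable under the simultaneous scaling of the $z_j$, under which $s_0$ has weight one. So none of them lies in $M$. Hence $M$ is integral and birational to $\cB_S$. It is the required dominated $\Gamma(\Phi_0)$-model.
\end{proof}

\section{Proof of Theorems \ref{th:three} and \ref{th:main}}\label{sec:main}

\begin{prop}\label{pr:smooth}
Let $\cB$ be either $\cB_S$ or the spectrum of an excellent regular domain of dimension at most $3$. The conjecture holds for every semi-local ring $R$ of a connected smooth affine $\cB$-scheme. In particular, $\cB$ is good.
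\end{prop}

\begin{proof}
Take a generically trivial bundle over $R$, and apply Lemma \ref{lem:univ}. Choose functions whose differentials form a basis of $\Omega^1_{R/\cB}$. They exhibit $R$ as a semi-local ring of an integral affine scheme $U$, \'etale over $X_0=\cB\times\A^d$. Theorem \ref{th:princ} applies to $X_0$, since $\cB_S\times\A^d$ has the same form as $\cB_S$. After shrinking $U$, the morphism to $T$ is defined on $U$.

Let $U_1\subset\overline\cG_U$ be the closure of a generic section of $\cG$. By the flattening theorem \cite[I, 5.2.2]{RG}, there is a blow-up $X_0'\to X_0$ in a non-zero ideal such that the strict transform of $U_1$ is flat over $X_0'$. It is then flat over the \'etale $X_0'$-scheme $U'=U\times_{X_0}X_0'$. It is also proper and birational over $U'$, so it equals $U'$. We get a $T$-morphism $U'\to\overline\cG$. By Theorem \ref{th:princ} and base change, there is a tower
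\[
Y_h\to\dots\to Y_1\to Y_0=\Spec R
\]
with a $T$-morphism $Y_h\to\overline\cG$. Thus $Y_h\to T$ is liftable.

Suppose that $Y_{i+1}\to T$ lifts to $Z$. Let $\cY\to\cX$ be the standard blow-up of smooth $\Z$-schemes from which $Y_{i+1}\to Y_i$ is obtained. Then $Y_{i+1}\to\cY\times T$ lifts to $\cY\times Z$, and $\cY\times T$ is good by Theorem \ref{th:liu}. By Theorem \ref{th:descent}, $Y_i\to\cX\times T$ is liftable, and hence so is $Y_i\to T$.

Therefore our bundle is pulled back from a generically trivial bundle on a smooth quasi-projective $\Z$-scheme. Apply Theorem \ref{th:liu} to the semi-local ring of that scheme at the images of the closed points of $\Spec R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:three}]
We may assume that $A$ is a domain. By Popescu's theorem \cite[Tag~07GC]{St}, the given ring is a filtered colimit of smooth $A$-algebras. The group, the bundle and its section over a non-empty principal open subset descend to one of them. Pass to the relevant connected component, semi-localize at the preimages of the maximal ideals, and apply Proposition \ref{pr:smooth}.
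\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Every regular local ring is a filtered colimit of regular local rings essentially of finite type over $\Z$ \cite{Po}, and we may take the homomorphisms to be local. In case (a), the group, the bundle, its generic section and the expression \eqref{eq:pi} descend to one of these rings. The $x_i$ are part of a regular system of parameters there, since their images in $\mathfrak m/\mathfrak m^2$ are linearly independent. Conditions (N1) and (N2) are unaffected by extension of the residue field. So (a) follows from (b) with $\Lambda=\Z_{(p)}$.

Assume (b). Take a generically trivial bundle over $R$, and apply Lemma \ref{lem:univ}. Let $X$ be an integral regular affine $\Lambda$-scheme of finite type whose local ring at a point $o$ is $R$. Shrink it so that the $x_i$ define a simple normal crossings divisor, the scheme $C=\{x_1=\dots=x_n=0\}$ is smooth over $\Lambda/\pi$, and the morphism to $T$ and the equality \eqref{eq:pi} are defined on $X$. The substitution $z_\alpha\mapsto u_\alpha$ gives a morphism $X\to\cB=\cB_S$. We will show that $\Spec R\to\cB\times T$ is liftable. Since $\cB$ is good, this proves the theorem.

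\medskip\noindent
\textbf{Step 1: a toric modification.}
In case (N1), let $P'\to\A^n$ be the blow-up of the origin, and let $(D_\rho)$ consist of the exceptional divisor alone. In case (N2), let $P'\to\A^n$ be a sequence of blow-ups as in (G) making the ideal $\mathfrak a=(x^\alpha)_{\alpha\in S}$ invertible, and let $(D_\rho)$ be all the toric prime divisors. In both cases $\mathfrak a\cO_{P'}=\cO(-\sum a_\rho D_\rho)$.

Put $X'=X\times_{\A^n}P'$ and $\cB'=\cB\times_{\A^n}P'$. The scheme $X'$ is obtained from $X$ by blowing up strata of simple normal crossings divisors. So it is regular and equals the derived fibre product. Consider the stack
\[
\cA=\Big[\Spec\Lambda[(e_\rho),y]\big/\big(y\textstyle\prod e_\rho^{a_\rho}-\pi\big)\ \Big/\ \prod_\rho\Gm\Big],
\]
where $t=(t_\rho)$ multiplies $e_\rho$ by $t_\rho$ and $y$ by $t^{-a}=\prod t_\rho^{-a_\rho}$. The divisors $D_\rho$ and the quotient of $\sum z_\alpha x^\alpha$ by a generator of $\mathfrak a\cO_{P'}$ define a morphism $\cB'\to\cA$. It is smooth, because on each chart $y$ can replace one of the coordinates $z_\alpha$.

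\medskip\noindent
\textbf{Step 2: the composite $X'\to\cA$ is smooth after shrinking $X$.}
By properness it suffices to check this at a point over $o$. Let $e_\rho$, $\rho\in J$, be the toric local equations of those $D_\rho$ which pass through the point. Write $\pi=u\prod_Je_\rho^{a_\rho}$. Some $a_\rho$ with $\rho\in J$ is positive, because $0\notin S$. We must show that the morphism
\[
X'\times\Gm^J\to\Spec\Lambda[(e_\rho)_{\rho\in J},y]\big/\big(y\textstyle\prod_Je_\rho^{a_\rho}-\pi\big)
\]
given near the point by $(t_\rho e_\rho,\ t^{-a}u)$ is smooth. The $e_\rho$ form a regular sequence on both sides. By the local flatness criterion, it suffices to check smoothness modulo the $e_\rho$. There the morphism is the function
\[
t^{-a}u:\ C\times Q\times\Gm^J\to\A^1_{\Lambda/\pi},
\]
where $Q$ is an affine chart of $\P^{n-1}$ in case (N1), and a toric orbit over the origin in case (N2). The source is smooth over $\Lambda/\pi$.

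Restrict the function to the fibre over $o\in C$, and use the $t_\rho^{-1}$ as the toric coordinates normal to $Q$. In case (N1) we get $f$ on an open subset $\{X_i\ne0\}$ of $\A^n_k$. In case (N2) we get $f_\tau$ on the torus, where $\tau$ is the face on which the cone of $Q$ attains its minimum. This face is compact, because $Q$ lies over the origin. In both cases the differential has no zero, by hypothesis. This proves smoothness.

\medskip\noindent
\textbf{Step 3: $X'\to\cB'\times T$ is liftable.}
The scheme $Z=X'\times_\cA\cB'$ is affine over $X'\times_\Lambda\cB'$ and smooth over both factors. On $Z\times T$ we have two pull-backs of the $\bH$-bundle of Lemma \ref{lem:univ}(i): one along $Z\to X'\to T$, and one along the second projection. Let $Z^+$ be the scheme of isomorphisms between them. It is smooth and quasi-projective over $\cB'\times T$, and $X'$ lifts to it. On $Z^+$ the two pull-backs of $\cG$ are isomorphic. The first has a generic section, because $Z^+\to X'$ is smooth and $X'\to X$ is birational. So the second has one too.

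\medskip\noindent
\textbf{Step 4: descent.}
By (G), there is a sequence $P_h\to\dots\to P_0=\A^n$ of toric blow-ups with centers of codimension $2$ such that $P_h$ maps to $P'$. Put
\[
\cB_i=\cB\times_{\A^n}P_i,\qquad X_i=\Spec R\times_{\A^n}P_i.
\]
Each $\cB_i$ is covered by schemes of the form $\cB_{S'}$. So it is regular, and it is good by Proposition \ref{pr:smooth}. In such a chart, the next center is obtained by setting two of the $x$-coordinates equal to zero. It has codimension $2$, and it is regular by the argument given for $\cB_S$. Hence $\cB_{i+1}\to\cB_i$ is a standard blow-up, and $X_{i+1}\to X_i$ is its derived base change.

Base change of $Z^+$ along the birational morphism $\cB_h\to\cB'$ shows that $X_h\to\cB_h\times T$ is liftable. Applying Theorem \ref{th:descent} $h$ times, we find that $\Spec R\to\cB\times T$ is liftable. Theorem \ref{th:main} follows.
\end{proof}

\begin{thebibliography}{SGA3}

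\bibitem[AK]{AK} D.~Abramovich, K.~Karu, \emph{Weak semistable reduction in characteristic $0$}, Invent. Math. 139 (2000).

\bibitem[Al]{Al} J.~Alper, \emph{Adequate moduli spaces and geometrically reductive group schemes}, Algebr. Geom. 1 (2014).

\bibitem[BC]{BC} A.~Bouthier, K.~\v{C}esnavi\v{c}ius, \emph{Torsors on loop groups and the Hitchin fibration}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).

\bibitem[C]{C} K.~\v{C}esnavi\v{c}ius, \emph{Grothendieck--Serre in the quasi-split unramified case}, Forum Math. Pi 10 (2022).

\bibitem[CF]{CF} K.~\v{C}esnavi\v{c}ius, R.~Fedorov, \emph{Unramified Grothendieck--Serre for isotropic groups}, J. Eur. Math. Soc., doi:10.4171/jems/1725.

\bibitem[CHS]{CHS} J.-L.~Colliot-Th\'el\`ene, D.~Harari, A.~Skorobogatov, \emph{Compactification \'equivariante d'un tore (d'apr\`es Brylinski et K\"unnemann)}, Expo. Math. 23 (2005).

\bibitem[CS]{CS} J.-L.~Colliot-Th\'el\`ene, J.-J.~Sansuc, \emph{Principal homogeneous spaces under flasque tori: applications}, J. Algebra 106 (1987).

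\bibitem[CJS]{CJS} V.~Cossart, U.~Jannsen, S.~Saito, \emph{Desingularization: invariants and strategy. Application to dimension $2$}, Lecture Notes in Math. 2270, Springer, 2020.

\bibitem[DS]{DS} C.~De~Concini, T.~A.~Springer, \emph{Compactification of symmetric varieties}, Transform. Groups 4 (1999).

\bibitem[El]{El} R.~Elkik, \emph{Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'Ec. Norm. Sup\'er. 6 (1973).

\bibitem[FP]{FP} R.~Fedorov, I.~Panin, \emph{A proof of the Grothendieck--Serre conjecture on principal bundles over regular local rings containing infinite fields}, Publ. Math. IH\'ES 122 (2015).

\bibitem[Go]{Go} R.~Goward, \emph{A simple algorithm for principalization of monomial ideals}, Trans. Amer. Math. Soc. 357 (2005).

\bibitem[Gu1]{Gu1} N.~Guo, \emph{The Grothendieck--Serre conjecture over semilocal Dedekind rings}, Transform. Groups 27 (2022).

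\bibitem[Gu2]{Gu2} N.~Guo, \emph{Grothendieck--Serre for quasi-split groups over two-dimensional regular local rings}, arXiv:2611.29864.

\bibitem[GL]{GL} N.~Guo, F.~Liu, \emph{Grothendieck--Serre for constant reductive group schemes}, arXiv:2301.12460.

\bibitem[GP]{GP} N.~Guo, I.~Panin, \emph{On the Grothendieck--Serre conjecture for projective smooth schemes over a DVR}, arXiv:2302.02842.

\bibitem[KMM]{KMM} J.~Koll\'ar, Y.~Miyaoka, S.~Mori, \emph{Rationally connected varieties}, J. Algebraic Geom. 1 (1992).

\bibitem[Ko]{Ko} A.~G.~Kouchnirenko, \emph{Poly\`edres de Newton et nombres de Milnor}, Invent. Math. 32 (1976).

\bibitem[Li]{Li} S.~Li, \emph{An equivariant compactification for adjoint reductive group schemes}, preprint, 2023.

\bibitem[Liu]{Liu} F.~Liu, \emph{The unramified Grothendieck--Serre conjecture}, arXiv:2609.20015.

\bibitem[Mac]{Mac} S.~MacLane, \emph{A construction for absolute values in polynomial rings}, Trans. Amer. Math. Soc. 40 (1936).

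\bibitem[Ol]{Ol} M.~Olsson, \emph{Logarithmic geometry and algebraic stacks}, Ann. Sci. \'Ec. Norm. Sup\'er. 36 (2003).

\bibitem[Pan]{Pan} I.~Panin, \emph{Proof of the Grothendieck--Serre conjecture on principal bundles over regular local rings containing a field}, Izv. Math. 84 (2020).

\bibitem[Po]{Po} D.~Popescu, \emph{On a question of Swan}, with an appendix by K.~\v{C}esnavi\v{c}ius, Algebr. Geom. 6 (2019).

\bibitem[RG]{RG} M.~Raynaud, L.~Gruson, \emph{Crit\`eres de platitude et de projectivit\'e}, Invent. Math. 13 (1971).

\bibitem[SGA3]{SGA3} M.~Demazure, A.~Grothendieck, \emph{Sch\'emas en groupes}, Lecture Notes in Math. 151--153, Springer, 1970.

\bibitem[St]{St} \emph{The Stacks Project}, stacks.math.columbia.edu.

\bibitem[TV]{TV} B.~To\"en, G.~Vezzosi, \emph{Homotopical algebraic geometry II: geometric stacks and applications}, Mem. Amer. Math. Soc. 193 (2008).

\bibitem[Tu]{Tu} A.~Tursunbaev, \emph{The Colliot-Th\'el\`ene conjecture on the isotropy of quadratic forms}, arXiv:2612.04284.

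\end{thebibliography}

\end{document}
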